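\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{slod}{$\lambda$-lemma [S\l{}odkowski]}
\newtheorem*{glue}{Gluing Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\hat{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\db}{\bar\partial}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{The $\lambda$-lemma over open Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend S\l{}odkowski's $\lambda$-lemma from the disk to every non-compact Riemann surface: any holomorphic motion, with arbitrary monodromy, extends to a multivalued holomorphic motion of the sphere. This follows from a $\lambda$-lemma that is equivariant under Fuchsian groups acting on the parameter. The statement fails over every compact surface. In general the extension cannot be chosen single-valued, even if the monodromy is trivial.
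\end{abstract}

\maketitle

\section{Introduction}

A holomorphic motion of a set $A\subset\CC$ over a Riemann surface $X$ amounts to a collection of holomorphic maps $X\to\CC$ with pairwise disjoint graphs, whose values at a base point form $A$. We call these maps the \emph{leaves}. The notion comes from holomorphic dynamics \cite{L,MSS}, where it was shown that a motion extends to the closure of $A$. Bers and Royden \cite{BR} and Sullivan and Thurston \cite{ST} extended it to the whole sphere, locally in the parameter. Over the unit disk $\Delta$ there is a global result \cite{Sl}.

\begin{slod}
Every holomorphic motion over $\Delta$ is contained in a holomorphic motion of $\CC$ over $\Delta$.
\end{slod}

Chirka \cite{Ch} proved this by solving a nonlinear $\db$-equation. Bedford and Firsova \cite{BF} gave a geometric proof, in which tori are filled by holomorphic disks trapped in pseudoconvex domains. Earle, Kra and Krushkal \cite{EKK} made the extension equivariant under groups that act on the sphere and fix the parameter. Families of Riemann surfaces over $\Delta$ are treated in \cite{EKK,FL}.

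The literal statement fails when $X$ is not simply connected, because the leaves may be braided over a loop. See \cite{BJMS,GJ}, and also \cite{J,Sh}, which disprove a criterion proposed in \cite{Ch}. Work on Riemann surfaces has therefore concentrated on motions whose braids, or \emph{monodromy}, are trivial. The purpose of this paper is to remove all such hypotheses by allowing the leaves to be permuted along loops.

A \emph{multivalued holomorphic motion} over $X$ is a holomorphic motion over the universal cover $\tilde X$ whose set of leaves is invariant under the deck group. The action of the deck group on the leaves is the \emph{holonomy}. Thus a multivalued motion of $\CC$ is a foliation of $X\times\CC$ by holomorphic curves that are coverings of $X$. Ordinary motions are those with trivial holonomy, and over $\Delta$ the two notions coincide.

\begin{theorem}\label{te:main}
Let $X$ be a connected Riemann surface. If $X$ is not compact, then every holomorphic motion over $X$, ordinary or multivalued, is contained in a multivalued holomorphic motion of $\CC$ over $X$. If $X$ is compact, this fails for some motion of a single point.
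\end{theorem}

The positive part comes from an equivariant $\lambda$-lemma in which the group is allowed to move the parameter.

\begin{theorem}\label{te:equiv}
Let $\cA$ be a holomorphic motion over $\Delta$ with at least three leaves. Let $G$ be a group of biholomorphisms $(\lambda,w)\mapsto(\gamma\lambda,M_\lambda w)$ of $\Delta\times\CC$ that permute the graphs of $\cA$. Assume that the maps $\gamma$ form a discrete group $\Gamma$ and that $\Delta/\Gamma$ is not compact. Then $\cA$ is contained in a $G$-invariant holomorphic motion of $\CC$ over $\Delta$.
\end{theorem}

The group $\Gamma$ may have torsion and may be infinitely generated. The case $\Gamma=\{1\}$ is the theorem of \cite{EKK}, which we use. The same method applies to fibers of any genus.

\begin{theorem}\label{te:family}
Let $M\to X$ be a holomorphic family of hyperbolic Riemann surfaces of finite type over a non-compact Riemann surface. Then $M$ has a foliation by holomorphic curves that are coverings of $X$.
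\end{theorem}

It was asked in \cite{BJMS} whether trivial monodromy is enough for a single-valued extension. The answer is negative, so holonomy is needed even in that case.

\begin{theorem}\label{te:counter}
There is a holomorphic motion of five points over a torus with three holes that has trivial monodromy and is not contained in any ordinary holomorphic motion of $\CC$.
\end{theorem}

Theorem \ref{te:counter} contradicts \cite[Theorem 1]{Sh} and \cite[Theorem D]{JM}, where a positive answer is claimed. In the arXiv version of \cite{JM}, the proof of Theorem C takes a solution $g$ of Chirka's equation and deduces from uniqueness that $g\circ\gamma=g$ for all deck transformations $\gamma$. However, $g\circ\gamma$ and $g$ need not agree at the base point.

We do not know whether Theorems \ref{te:equiv} and \ref{te:family}, where the fibers are hyperbolic, remain true over a compact base. There we obtain only an invariant probability measure on the space of extensions (Proposition \ref{pr:measure}).

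The proof starts by cutting the base into disks and completing each disk to a sphere. Over each sphere we construct a foliation by solving a perturbed $\db$-equation, as in \cite{Ch} and in Gromov's work \cite{Gr} on $S^2\times S^2$. The main point is to make neighboring foliations match. We attach to each sphere long necks on which the perturbation is given by the neighbor's foliation, solve this circular problem by a fixed point theorem, and stretch the necks. Winding numbers then force the foliations to agree.

Section \ref{sec:back} contains the background. In Section \ref{sec:glue} we state the Gluing Theorem and derive the positive results from it. Section \ref{sec:not} fixes notation and describes the spheres, and Section \ref{sec:dbar} treats the $\db$-equation. The Gluing Theorem is proved in Section \ref{sec:proof}. The two counterexamples are in Section \ref{sec:ex}, which depends only on Section \ref{sec:back}.

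\section{Background}\label{sec:back}

\subsection{Holomorphic motions and foliations}
A motion is \emph{normalized} if the constants $0,1,\infty$ are leaves. Three leaves can always be normalized by M\"obius maps depending holomorphically on the parameter. The leaves other than $\infty$ are then called \emph{finite}. From now on, a \emph{foliation} over a connected Riemann surface $B$ means an ordinary normalized motion whose graphs cover $B\times\CC$.

Let $\cN(B)$ consist of the holomorphic maps $B\to\C\setminus\{0,1\}$ and the constants $0,1,\infty$. By Montel's theorem it is a compact metrizable space. By Hurwitz's theorem, two limits of maps with disjoint graphs either coincide or have disjoint graphs. Hence the closure in $\cN(B)$ of a normalized motion is a motion, and foliations are closed subsets of $\cN(B)$. For the same reason, the foliations over $B$ form a compact space in the Hausdorff topology. If $\cF_n\to\cF$ and $(x_n,w_n)\to(x,w)$, then the leaf of $\cF_n$ through $(x_n,w_n)$ converges to the leaf of $\cF$ through $(x,w)$.

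\begin{theorem}[\cite{EKK}]\label{te:ekk}
Let $f_\lambda:A\to\CC$, $\lambda\in\Delta$, be a holomorphic motion of a closed set with at least three points, and let $H$ be a group of M\"obius maps preserving $A$. Suppose that for all $M\in H$ and $\lambda\in\Delta$ there is a M\"obius map $M_\lambda$ with $f_\lambda\circ M=M_\lambda\circ f_\lambda$ on $A$. Then $f_\lambda$ extends to a holomorphic motion of $\CC$ that satisfies the same identities on $\CC$.
\end{theorem}

\subsection{Slope fields}
Let $\cF$ be a foliation over a domain $U\subset\C$. Its \emph{slope field} is the function $v(\lambda,w)=g'(\lambda)$ on $U\times\C$, where $g$ is the leaf through $(\lambda,w)$. It is continuous, and it depends continuously on $\cF$ in the topology of locally uniform convergence. Put $\ell(t)=t(1+|\log t|)$ and $\ell(0)=0$. The following estimates are standard.

\begin{lemma}\label{lem:slope}
For $\lambda$ in a compact subset of $U$,
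\begin{align}
|v(\lambda,w)|&\le C\,\ell(|w|),\label{eq:growth}\\
|v(\lambda,w_1)-v(\lambda,w_2)|&\le C_R\,\ell(|w_1-w_2|)\qquad\text{if } |w_1|,|w_2|\le R,\label{eq:loglip}
\end{align}
with constants independent of $\cF$.
\end{lemma}

\begin{proof}
By Landau's inequality, a holomorphic function $\phi$ on $U$ that omits $0$ and $1$ satisfies $|\phi'|\le C\ell(|\phi|)$ on the compact set. This gives \eqref{eq:growth}, and also \eqref{eq:loglip} if $w_1w_2=0$. Now let $0<|w_2|\le|w_1|$ and $w_1\ne w_2$, and let $g_1,g_2$ be the corresponding leaves. The function $\phi=1-g_2/g_1$ omits $0$ and $1$, and
$$\frac{g_1'-g_2'}{g_1-g_2}=\frac{\phi'}{\phi}+\frac{g_1'}{g_1}.$$
At $\lambda$ the right side is $O\big(1+|\log|w_1-w_2||+|\log|w_1||\big)$. Since $|w_1-w_2|/2\le|w_1|\le R$, we get \eqref{eq:loglip}.
\end{proof}

\subsection{Teichm\"uller theory}\label{sec:teich}
We use the following classical facts; see \cite{Hu}.

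\smallskip
(T1) \cite{Be} The Teichm\"uller space $\cT$ of a hyperbolic surface of finite type is a contractible bounded domain. Every holomorphic family of such surfaces over a simply connected base is pulled back from the universal family by a holomorphic map to $\cT$. The universal cover of the universal family is the Bers fiber space. It is the complement in $\cT\times\CC$ of the graphs of a normalized holomorphic motion of the closed lower half-plane. Its deck transformations act on the fibers by M\"obius maps and permute these graphs.

\smallskip
(T2) For the sphere with five punctures, $\cT\subset\C^2$. Each $t\in\cT$ gives a five-point set $A_t\supset\{0,1,\infty\}$, which moves holomorphically. A path from $t$ to $t'$ determines an isotopy class of homeomorphisms $(\CC,A_t)\to(\CC,A_{t'})$, independent of the path. This class contains a unique quasiconformal map whose Beltrami coefficient has the least norm $k$. For $t\neq t'$, these \emph{Teichm\"uller maps} are exactly the maps with Beltrami coefficient $k\bar\phi/|\phi|$, $0<k<1$. Here $\phi\ne0$ belongs to the two-dimensional space of integrable holomorphic quadratic differentials on $\CC\setminus A_t$. There is a holomorphic map $\Delta\to\cT$ that sends $0$ to $t$ and $k$ to $t'$.

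\smallskip
(T3) \cite{BR} A foliation over $B$ defines a quasiconformal map from the fiber over $x$ to the fiber over $y$. Its Beltrami coefficient is a holomorphic function of $y$ with values in the unit ball of $L^\infty$.

\section{The Gluing Theorem and the $\lambda$-lemma}\label{sec:glue}

Let $\cA$ be a closed normalized motion over $\Delta$, and let $\Omega\ne\emptyset$ be the complement of its graphs in $\Delta\times\CC$. Let $G$ be a group of biholomorphisms of $\Omega$ of the form
$$T(\lambda,w)=(\gamma\lambda,\tau(\lambda,w)),\qquad\gamma\in\Aut(\Delta).$$
They are not required to extend beyond $\Omega$. Let $\Gamma$ be the image and $K$ the kernel of the homomorphism $T\mapsto\gamma$. We always assume that $\Gamma$ is discrete. A foliation containing $\cA$ is \emph{invariant} under a subgroup of $G$ if the subgroup permutes the graphs that lie in $\Omega$.

\begin{glue}
Assume that $\Delta/\Gamma$ is not compact. If $\cA$ is contained in a $K$-invariant foliation over $\Delta$, then it is contained in a $G$-invariant one.
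\end{glue}

\begin{proof}[Reduction of Theorem \ref{te:equiv} to the Gluing Theorem]
Normalize $\cA$, conjugate $G$ accordingly, and replace $\cA$ by its closure. If $\Omega=\emptyset$, we are done. Otherwise Theorem \ref{te:ekk} provides a $K$-invariant foliation, and the Gluing Theorem applies.
\end{proof}

\begin{proof}[Reduction of Theorem \ref{te:family} to the Gluing Theorem]
If $\tilde X=\C$, then by (T1) the family becomes a product over $\tilde X$. Its holomorphic sections are the constants, so the product foliation descends to $M$.

If $\tilde X=\Delta$, then by (T1) the universal cover of $M$ is a domain $\Omega$ as above. Let $G$ be its deck group. Then $\Delta/\Gamma=X$, and $K$ acts by M\"obius maps that permute the graphs of $\cA$. Theorem \ref{te:ekk} and the Gluing Theorem give a $G$-invariant foliation, and its leaves in $\Omega$ descend to $M$.
\end{proof}

\begin{proof}[Reduction of Theorem \ref{te:main}, for non-compact $X$, to Theorem \ref{te:equiv}]
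Suppose first that there are at least three leaves. If $\tilde X=\Delta$, apply Theorem \ref{te:equiv} to the deck group. If $\tilde X=\C$, normalize three leaves. By Picard's theorem the constants form the only motion of $\CC$ that contains the given one, so this motion is invariant.

It remains to enlarge a motion with one or two leaves. Recall that holomorphic vector bundles on a non-compact Riemann surface are trivial and that their exact sequences split. Hence one single-valued leaf can be moved to $\infty$, and two single-valued leaves to $0$ and $\infty$, by M\"obius maps holomorphic on $X$. We then add constant leaves.

If two leaves are interchanged by the holonomy, move them to $0$ and $\infty$ over the corresponding double cover. The covering involution $\iota$ now acts by $(x,w)\mapsto(\iota x,u(x)/w)$, where $u$ is holomorphic, has no zeros, and satisfies $u\circ\iota=u$. We add the invariant pair of leaves $\pm\sqrt u$.
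\end{proof}

\section{Notation and terminology}\label{sec:not}

Until the end of Section \ref{sec:proof} we keep the setting of Section \ref{sec:glue} and assume that $\cA$ is contained in a $K$-invariant foliation over $\Delta$.

\subsection{Admissible foliations and fields}
A foliation over a domain $U\subset\Delta$ is \textbf{admissible} if it contains $\cA|_U$ and is $K$-invariant. Admissible foliations form a non-empty compact space $\cE(U)$. Applying $T\in G$ to the graphs in $\Omega$, and keeping the leaves of $\cA$, gives a homeomorphism $\cE(U)\to\cE(\gamma U)$ that depends only on $\gamma$.

Let $\cV(U)$ be the closed convex hull of the slope fields of $\cE(U)$ in the Fr\'echet space $C(U\times\C)$. It is compact, so its topology is that of pointwise convergence. Every $v\in\cV(U)$ satisfies \eqref{eq:growth} and \eqref{eq:loglip}, and
\begin{equation}\label{eq:onA}
v(\lambda,a(\lambda))=a'(\lambda)\qquad\text{for all finite leaves }a\in\cA.
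\end{equation}
Define $\gamma_*v$ by \eqref{eq:onA} off $\Omega$, and on $\Omega$ by
\begin{equation}\label{eq:push}
(\gamma_*v)(T(\lambda,w))=\frac{\tau_\lambda(\lambda,w)+\tau_w(\lambda,w)\,v(\lambda,w)}{\gamma'(\lambda)}.
\end{equation}
On slope fields this is the action on foliations just described. The formula is affine and is continuous for pointwise convergence. Therefore $\gamma_*:\cV(U)\to\cV(\gamma U)$ is an affine homeomorphism, independent of the choice of $T$ over $\gamma$.

\subsection{Pieces and slits}
Let $O\subset\Delta/\Gamma$ be a compact connected subsurface whose boundary is smooth, \emph{non-empty}, and free of cone points. Let $D\subset\Delta$ be the preimage of the interior of $O$.

Cut $O$ into disks, each with at most one cone point, along finitely many disjoint real-analytic arcs. The arcs avoid the cone points and end transversally on $\partial O$. After replacing each arc by two parallel copies, we may assume that each arc borders two different disks. Prolong the arcs slightly beyond $O$.

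The lifts of the closed disks to $\Delta$ are called \textbf{pieces}, and the lifts of the prolonged closed arcs are called \textbf{slits}. A piece $P$ is a closed Jordan domain with finite stabilizer $\Gamma_P$. A \textbf{flag} is a pair $e=(P,\alpha)$ of a piece and a slit that borders it. The opposite flag is $\bar e=(P',\alpha)$, where $P'$ is the other piece bordering $\alpha$. The group $\Gamma$ acts freely on slits and on flags, with finitely many orbits.

We make the following choices $\Gamma$-equivariantly.
\begin{enumerate}
\item For each slit $\alpha$, a univalent map $\phi_\alpha$ on a neighborhood of $[-1,1]$ with $\phi_\alpha([-1,1])=\alpha$. For a small $\delta>0$, let $\zeta=s+i\theta$ be the coordinate on the cylinder $\C/\frac{2\pi i}{\delta}\mathbb Z$, and put
$$q_\alpha(\zeta)=\phi_\alpha(\cosh\delta\zeta),\qquad N_\alpha=q_\alpha(\{|s|<3\}).$$
We take $\delta$ so small that the $N_\alpha$ have disjoint compact closures in $\Delta$. Note that $q_\alpha(-\zeta)=q_\alpha(\zeta)$, and that $q_\alpha$ maps each of $\{-3<s<0\}$ and $\{0<s<3\}$ conformally onto $N_\alpha\setminus\alpha$.
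\item For each piece $P$, a round disk $U_P\Subset\Delta$ that contains $P$ and contains $\overline{N_\alpha}$ for all flags $(P,\alpha)$. We take a hyperbolic disk centered at a fixed point of $\Gamma_P$.
\item For each piece $P$, a field $v_P\in\cV(\Delta)$. It can be made $\Gamma_P$-invariant by averaging.
\end{enumerate}

\subsection{Spheres with necks}
Fix a piece $P$. Remove from the $\lambda$-sphere the slits that border $P$. For each flag $e=(P,\alpha)$, take a copy $Z_e$ of the half-cylinder $\{s>-3\}$, glue its part $\{-3<s<0\}$ to $N_\alpha\setminus\alpha$ by $q_\alpha$, and add a point at $s=+\infty$. The result is a compact Riemann surface $\Sigma_P$ of genus zero. Each $\gamma\in\Gamma$ induces a biholomorphism $\Sigma_P\to\Sigma_{\gamma P}$.

Let $\sigma(s)=s$ for $s\le2$, and continue $\sigma$ as a zigzag between $1$ and $2$:
$$\sigma(s)=s-2k\ \text{ on }[2k+1,2k+2],\qquad\sigma(s)=2k+4-s\ \text{ on }[2k+2,2k+3],\qquad k\ge0.$$
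For an integer $n\ge1$, define a Lipschitz map $p:\Sigma_P\to\overline{U_P}$ as follows.
\begin{itemize}
\item On $U_P$ with the slits removed, $p$ is the identity. Outside $U_P$ it is the reflection in $\partial U_P$.
\item On $\{-3<s\le2n+2\}\subset Z_e$, we set $p(s+i\theta)=q_\alpha(\sigma(s)+i\theta)$.
\item On the remaining disk $\{2n+2\le s\le+\infty\}$, $p$ is any Lipschitz extension with values in $N_\alpha$, chosen equivariantly.
\end{itemize}
The \textbf{neck} of $e$ is the set $\{2\le s\le2n+2\}\subset Z_e$. The map $p$ sends it into a compact subset of $N_\alpha\setminus\alpha$. Let $Y_P\subset\Sigma_P$ be the union of the slit disk $U_P$ and the sets $\{-3<s<2\}\subset Z_e$. This domain does not depend on $n$. The map $p$ is holomorphic on $Y_P$ and on each band $\{2k+1<s<2k+2\}$, $0\le k\le n$.

\section{A perturbed Cauchy--Riemann equation}\label{sec:dbar}

By \eqref{eq:loglip}, our perturbations will be only log-Lipschitz. We first check that positivity of intersections survives. Differential inequalities arising from rough almost complex structures are studied in \cite{Ro}; we give a direct proof of what we need.

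\begin{lemma}\label{lem:pos}
Let $h\in W^{1,4}_{\rm loc}$ be a function on a connected Riemann surface such that locally $|\db h|\le C\ell(|h|)$. Then either $h\equiv0$, or the zeros of $h$ are isolated and have positive index.
\end{lemma}

\begin{proof}
We work on a small coordinate disk. After multiplying $h$ by a constant, we may assume that $t:=-\log|h|\ge2$ and $|\db h|\le C|h|t$. Where $h\ne0$, write $L=\log h=-t+i\vartheta$. Then $|\db L|\le Ct$. The Jacobian of $L$ is $J=|\partial L|^2-|\db L|^2$, and
$$|\nabla t|^2+|\nabla\vartheta|^2=2J+4|\db L|^2.$$
Let $\eta\geq0$ be a cutoff function, let $m>2$, and put $\chi=\max(1/t-1/m,0)$. The function $\eta^2\chi$ has compact support in $\{h\ne0\}$, so $\int d(\eta^2\chi)\wedge d\vartheta=0$. That is,
$$\int_{\{t<m\}}\eta^2t^{-2}J=-2\int\eta\chi\,d\eta\wedge d\vartheta.$$
Hence the finite quantity $I_m=\int_{\{t<m\}}\eta^2t^{-2}(|\nabla t|^2+|\nabla\vartheta|^2)$ satisfies
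$$I_m\le4\|\nabla\eta\|_2\,I_m^{1/2}+4C^2\|\eta\|_2^2,$$
and so it is bounded independently of $m$.

Let $B$ be a disk on which $\eta=1$ and $h\not\equiv0$. The functions $\psi_m=\log\min(t,m)$ have gradients bounded in $L^2(B)$, and they are uniformly bounded on a fixed open subset of $B$. By the Poincar\'e inequality they are bounded in $W^{1,2}(B)$. By Trudinger's inequality \cite[Chapter 7]{GT}, the integrals $\int_Be^{4\psi_m}$ are bounded. Thus $t\in L^4(B)$. In particular $h\neq0$ almost everywhere in $B$, and $c=\db h/h\in L^4(B)$. The Cauchy transform $b$ of $c$ is continuous, and $he^{-b}$ is holomorphic. This proves the assertion on $B$. By connectedness it holds everywhere.
\end{proof}

The next lemma is a log-Lipschitz version of the main step in \cite{Ch}.

\begin{lemma}\label{lem:sphere}
Let $\Sigma$ be a Riemann sphere. Let $\Psi(x,w)$ be a measurable $(0,1)$-form on $\Sigma$, depending on $w\in\C$, that satisfies \eqref{eq:growth} and \eqref{eq:loglip} uniformly in $x$. Then every point of $\Sigma\times\C^*$ lies on the graph of exactly one solution $g:\Sigma\to\C^*$, of class $W^{1,4}$, of the equation
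$$\db g=\Psi(x,g).$$
If $\Psi_j\to\Psi$ pointwise, with uniform constants in the estimates, then the solutions through a given point converge uniformly.
\end{lemma}

\begin{proof}
Fix a point $(x_0,e^{H_0})$. For a $(0,1)$-form $\beta\in L^4$, let $S\beta$ be the solution of $\db(S\beta)=\beta$ that vanishes at $x_0$. The operator $S$ is bounded into $W^{1,4}$ and compact into $C(\Sigma)$. Writing $g=e^H$, we must solve
$$H=H_0+S\Phi(\cdot,H),\qquad\Phi(x,H)=e^{-H}\Psi(x,e^H).$$
By \eqref{eq:growth}, $|\Phi|\le C(1+|H|)$. Suppose that $H=H_0+\kappa S\Phi(\cdot,H)$ with $0\le\kappa\le1$. Then we can write $\db H=cH+\beta$ with $|c|,|\beta|\le C$. It follows that
$$H=e^{Sc}\big(H_0+S(e^{-Sc}\beta)\big),$$
which is bounded in terms of $C$ and $H_0$. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} gives a solution for $\kappa=1$.

By \eqref{eq:loglip}, Lemma \ref{lem:pos} applies to the difference of two solutions. The indices of the zeros of a function $\Sigma\to\C$ add up to zero. So two solutions that meet are equal. The last assertion follows from the bound on $H$, the compactness of $S$, and uniqueness.
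\end{proof}

\section{Proof of the Gluing Theorem}\label{sec:proof}

\subsection{Foliations over the spheres}
Fix $n$. Let $\mathcal C$ be the set of families $u=(u_e)$, indexed by the flags $e=(P,\alpha)$, such that
$$u_e\in\cV(N_\alpha\setminus\alpha),\qquad u_{\gamma e}=\gamma_*u_e.$$
This is a finite product of non-empty compact convex sets. For $u\in\mathcal C$, consider on each $\Sigma_P$ the equation
\begin{equation}\label{eq:main}
\db g=\begin{cases}u_e(p,g)\,\db p&\text{on the neck of }e,\\ v_P(p,g)\,\db p&\text{outside the necks.}\end{cases}
\end{equation}
Lemma \ref{lem:sphere} applies to it, and the solutions are holomorphic wherever $p$ is. By \eqref{eq:onA} and the chain rule, $a\circ p$ is a solution for every leaf $a\ne0,\infty$ of $\cA$. In particular the constant $1$ is a solution. For every solution $g$ that is not of the form $a\circ p$, the map $(p,g)$ takes values in $\Omega$.

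Let $T=(\gamma,\tau)\in G$, and let $g$ be a solution of the latter kind. If $\db g=v(p,g)\db p$, then by \eqref{eq:push}
$$\db\big(\tau(p,g)\big)=(\tau_\lambda+\tau_wv)\,\db p=(\gamma_*v)\big(\gamma\circ p,\tau(p,g)\big)\,\db(\gamma\circ p).$$
So $T$ carries such solutions on $\Sigma_P$ to solutions on $\Sigma_{\gamma P}$.

Restrict the solutions to $Y_P$ and add the constants $0$ and $\infty$. We get a foliation $\cF_P(u)$ over $Y_P$ that contains the pullback of $\cA$. The family $(\cF_P(u))$ is $G$-equivariant, and in particular each member is $K$-invariant.

\subsection{The fixed point}

\begin{lemma}\label{lem:fix}
For each $n$ there is $u\in\mathcal C$ with the following property. For every flag $e=(P,\alpha)$, with opposite flag $(P',\alpha)$, the field $u_e$ is the slope field of $\cF_{P'}(u)$ over $N_\alpha\setminus\alpha\subset Y_{P'}$.
\end{lemma}

\begin{proof}
Given $u$, let $u'_e$ be the slope field in the statement. By the previous subsection, $u'\in\mathcal C$. By Lemma \ref{lem:sphere} and the Cauchy estimates, the value of $u'_e$ at each point depends continuously on $u$. So $u\mapsto u'$ is a continuous self-map of $\mathcal C$, and the Schauder--Tychonoff theorem gives a fixed point.
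\end{proof}

Let $\cF^n_P$ be the foliations given by this fixed point. Along a subsequence $n\to\infty$, they converge to a $G$-equivariant family of foliations $\cF_P$ over the domains $Y_P$.

\subsection{Matching along a slit}
Fix opposite flags $e=(P,\alpha)$ and $\bar e=(P',\alpha)$. Let $\cF^n$ be the restriction of $\cF_P^n$ to $\{-3<s<2\}\subset Z_e$. Let $\cG^n$ consist of the functions $\zeta\mapsto g(-\zeta)$, where $g$ is a leaf of $\cF^n_{P'}$ written in the coordinate of $Z_{\bar e}$. This is a foliation over $\{-2<s<3\}$. Denote the limits by $\cF$ and $\cG$.

\begin{proposition}\label{pr:match}
The foliations $\cF$ and $\cG$ coincide over $\{|s|<1\}$.
\end{proposition}

\begin{proof}
Write $\wind(h,s)$ for the winding number of the loop $\theta\mapsto h(s+i\theta)$ around $0$, when this loop avoids $0$.

Over $\{0<s<3\}$, a finite leaf $g$ of $\cG^n$ has the form $\tilde g\circ q_\alpha$, where $\tilde g$ is a leaf of $\cF^n_{P'}$ over $N_\alpha\setminus\alpha$. By Lemma \ref{lem:fix}, $\tilde g'=u_e(\lambda,\tilde g)$. Put
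$$\hat g(s+i\theta)=g(\sigma(s)+i\theta),\qquad-2<s\le2n+2.$$
This function is holomorphic for $s<2$ and equals $\tilde g\circ p$ on the neck of $e$. So it solves equation \eqref{eq:main} of the sphere $\Sigma_P$ on this part of $Z_e$. We have two facts.
\begin{enumerate}
\item[(a)] If $f$ is a solution on $\Sigma_P$, then $\wind(f-\hat g,s)$ is a non-decreasing function of $s$ on the set where it is defined. This follows from Lemma \ref{lem:pos}.
\item[(b)] We have $\wind(f,s)=0$ for such $f$, and $\wind(g_1-g_2,s)=0$ for distinct finite leaves $g_1,g_2$ of $\cG^n$. Indeed, these functions extend without zeros to a sphere. The second statement passes to the limit $\cG$.
\end{enumerate}

Let $f\neq0,\infty$ be a leaf of $\cF$. It is a limit of leaves $f^n$ of $\cF^n$, which we regard as solutions on $\Sigma_P$. On the annulus $B=\{1<s<2\}$ consider the holomorphic functions
$$f^n_k(\zeta)=f^n(\zeta+2k),\qquad0\le k\le n.$$
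They lie in the compact metric space $\cN(B)$. So there are indices $j=j(n)<k=k(n)$ for which the distance between $f^n_j$ and $f^n_k$ tends to zero. Along a subsequence, both converge to the same $f_*\in\cN(B)$.

\smallskip
\emph{Step 1: $f_*$ is a leaf of $\cG$.} This is clear if $f_*\equiv\infty$. Otherwise let $g$ be the leaf of $\cG$ through a point of the graph of $f_*$, and let $g^n\in\cG^n$ converge to $g$. Suppose that $f_*\ne g$. By the argument principle there are $1<s_1<s_2<2$ with
$$\wind(f_*-g,s_1)<\wind(f_*-g,s_2).$$
But $s_2+2j<s_1+2k$, so for large $n$ fact (a) gives
$$\wind(f_*-g,s_2)=\wind(f^n-\hat g^n,s_2+2j)\le\wind(f^n-\hat g^n,s_1+2k)=\wind(f_*-g,s_1).$$
This is a contradiction.

\smallskip
\emph{Step 2: if $g$ is a finite leaf of $\cG$ and $|s|<1$, then $\wind(f-g,s)\le0$ whenever it is defined.} Replacing $g$ by a nearby leaf does not change the winding number, so we may assume that $g\ne f_*$. Let $g^n\in\cG^n$ converge to $g$. By (a), for large $n$,
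$$\wind(f-g,s)=\wind(f^n-g^n,s)\le\wind(f^n_k-g^n,3/2).$$
For large $n$ the right side equals $\wind(f_*-g,3/2)$ if $f_*$ is finite, and $\wind(f^n_k,3/2)$ if $f_*\equiv\infty$. In both cases it is zero, by Step 1 and (b).

\smallskip
\emph{Step 3: conclusion.} Let $g$ be the leaf of $\cG$ through a point of the graph of $f$ over $\{|s|<1\}$. Then $g\ne0,\infty$, so Step 2 also applies with the roles of $e$ and $\bar e$ exchanged. The change of coordinate $\zeta\mapsto-\zeta$ reverses the orientation of the circles, so it gives $\wind(f-g,s)\ge0$. Thus $\wind(f-g,s)=0$ whenever it is defined and $|s|<1$. Since the holomorphic function $f-g$ has a zero in this annulus, it vanishes identically.

So every leaf of $\cF$ is a leaf of $\cG$ over $\{|s|<1\}$, and the two foliations coincide there.
\end{proof}

\subsection{Gluing and exhaustion}

\begin{proposition}\label{pr:D}
One can assign to every disk $U\subset D$ a foliation $\cF_U\in\cE(U)$, compatibly with restriction and so that $\gamma\cF_U=\cF_{\gamma U}$ for all $\gamma\in\Gamma$.
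\end{proposition}

\begin{proof}
By continuation of leaves, it is enough to do this for small disks. Over the interior of a piece $P$ we use $\cF_P$.

Let $\alpha$ be a slit between $P$ and $P'$. The map $q_\alpha$ sends each of the two rectangles $\{|s|<1,\ 0<\pm\theta<\pi/\delta\}$ conformally onto a neighborhood of $\alpha\cap D$. Choose the rectangle whose part $s<0$ goes to the side of $\alpha$ on which $P$ lies. Its part $s>0$ then goes to the side of $P'$. Transport the common foliation of Proposition \ref{pr:match} from this rectangle by $q_\alpha$. By the definitions of $\cF$ and $\cG$, the result agrees with $\cF_P$ on the side of $P$ and with $\cF_{P'}$ on the side of $P'$. These foliations therefore fit together over $D$. They are admissible and equivariant because the $\cF_P$ are.
\end{proof}

\begin{proof}[End of the proof of the Gluing Theorem]
Since $\Delta/\Gamma$ is not compact, it is exhausted by subsurfaces $O_m$ as in Section \ref{sec:not}. Each disk $\Delta_r=\{|\lambda|<r\}$, $r<1$, lies in the corresponding set $D_m$ for large $m$. Apply Proposition \ref{pr:D} to $D_m$. By compactness of $\cE(\Delta_r)$ and a diagonal argument, a subsequence of the resulting foliations converges over every $\Delta_r$. The limit is an element of $\cE(\Delta)$. It is fixed by $\Gamma$, because the action of $\Gamma$ on admissible foliations is continuous. So it is $G$-invariant.
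\end{proof}

\subsection{Cocompact groups}

\begin{proposition}\label{pr:measure}
If $\Delta/\Gamma$ is compact, then $\cE(\Delta)$ carries a $\Gamma$-invariant Borel probability measure.
\end{proposition}

\begin{proof}
The group $\Gamma$ is residually finite, so it has subgroups $\Gamma_m$ of finite index tending to infinity. Fix a small closed disk $B\subset\Delta$ that is disjoint from its translates. Proposition \ref{pr:D} requires only that $O$ have non-empty boundary. So it applies to the preimage of $\Gamma_m$ in $G$, with $D_m=\Delta\setminus\Gamma_mB$.

The translate by $\gamma$ of the resulting family of foliations depends only on the coset $\gamma\Gamma_m$. For fixed $r<1$ it is defined over $\Delta_r$ for all but a bounded number of cosets. The uniform measure on the remaining cosets defines a probability measure on $\cE(\Delta_r)$. Take weak limits along a diagonal subsequence. The limit measures are compatible with restriction, so they define a measure on $\cE(\Delta)$. It is invariant because $\Gamma$ permutes the cosets and acts continuously.
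\end{proof}

\section{Counterexamples}\label{sec:ex}

\subsection{Compact base}
We count tangencies with a horizontal curve, as one does for holomorphic foliations.

\begin{proof}[Proof of Theorem \ref{te:main} for compact $X$]
Choose a non-constant meromorphic function $\phi$ on $X$ with more than $-\chi(X)$ distinct zeros. Suppose that $\phi^2$ is a leaf of a multivalued motion of $\CC$. For $x\in X$, let $\omega(x)$ be the differential at $x$ of the local leaf through $(x,0)$. This is a continuous $(1,0)$-form on $X$.

The constant $0$ is not a leaf, since it meets $\phi^2$. So in a coordinate $x$ centered at any point of $X$, the leaf through $(0,0)$ is $g(x)=cx^k+\cdots$ with $c\ne0$ and $k\ge1$. Estimate \eqref{eq:loglip} holds near $(0,0)$, because it is preserved by the holomorphic change of coordinates that normalizes three other leaves. Hence
$$\omega=\big(g'(x)+O(\ell(|g(x)|))\big)\,dx=kcx^{k-1}(1+o(1))\,dx.$$
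Thus the zeros of $\omega$ are isolated and have positive index. The indices add up to $-\chi(X)$. But $\omega$ vanishes at every zero of $\phi$, which is a contradiction.
\end{proof}

\subsection{Trivial monodromy}
Over a Teichm\"uller disk the extension is forced by the Schwarz lemma and Teichm\"uller's uniqueness theorem; this observation goes back to Earle \cite{Ea}. We apply it to a smoothed triangle of such disks.

\begin{proof}[Proof of Theorem \ref{te:counter}]
Let $\cT\subset\C^2$ be as in (T2).

\smallskip
\emph{Step 1: a triangle.} Fix $t_2\in\cT$, a number $0<k<1$, and linearly independent integrable quadratic differentials $\phi,\psi$ on $\CC\setminus A_{t_2}$. Let $t_1$ and $t_3$ be the points reached from $t_2$ by the Beltrami coefficients $k\bar\phi/|\phi|$ and $k\bar\psi/|\psi|$. The three points are distinct. Let $h_{ij}$ be the Teichm\"uller map from $t_i$ to $t_j$, and let $k_{ij}$ be the norm of its Beltrami coefficient.

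At the point $h_{21}(z)$, the Beltrami coefficient of $h_{23}\circ h_{12}=h_{23}\circ h_{21}^{-1}$ has modulus
$$\frac{k\,|u(z)-1|}{|1-k^2u(z)|},\qquad u=\frac{\phi/\psi}{|\phi/\psi|}.$$
This is a strictly monotone function of $\operatorname{Re}u$. It is not constant, since $\phi/\psi$ is a non-constant meromorphic function. So the composition is not a Teichm\"uller map, and
\begin{equation}\label{eq:tri}
h_{23}\circ h_{12}\ne h_{13}.
\end{equation}

\smallskip
\emph{Step 2: the surfaces.} Take three non-collinear points $z_1,z_2,z_3\in\C^2$. For $i<j$, give the complex line $L_{ij}$ through $z_i$ and $z_j$ the affine coordinate in which $z_i=0$ and $z_j=k_{ij}$. By (T2), the unit disk of $L_{ij}$ maps holomorphically to $\cT$ with $z_i\mapsto t_i$ and $z_j\mapsto t_j$.

Fix $r$ with $\max k_{ij}<r<1$, and let $C_r$ be the union of the three disks of radius $r$. Approximate the three maps on $\overline{C_r}$ by polynomial maps with the same values at the points $z_i$. Since the lines cross normally, these are the restrictions of one polynomial map $\Phi:\C^2\to\C^2$. Thus $\Phi(z_i)=t_i$, and if the approximation is close enough, $\Phi$ sends a neighborhood of $\overline{C_r}$ into $\cT$.

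Let $Q$ be the product of the equations of the three lines. Near each $z_i$ choose coordinates $(x,y)$, defined for $|x|,|y|\le\rho$, in which $Q=xy$. For small $\epsilon>0$, the curve $\{Q=\epsilon\}$ contains the three annuli $\{xy=\epsilon,\ |x|,|y|<\rho\}$. It also contains holomorphic graphs over the remaining parts of $C_r$, which converge to these parts as $\epsilon\to0$. Together they form a torus with three holes $X_\epsilon$, and $\Phi(X_\epsilon)\subset\cT$.

The sets $A_{\Phi(z)}$, $z\in X_\epsilon$, define a holomorphic motion of five points over $X_\epsilon$. Its monodromy is trivial, because it is pulled back from the contractible space $\cT$.

\smallskip
\emph{Step 3: a Schwarz lemma.} Let $z_i^\epsilon\in X_\epsilon$ be the point $x=y=\sqrt\epsilon$ in the $i$-th annulus. For $i<j$, let $c_{ij}(\epsilon)$ be the supremum of $|b(z_j^\epsilon)|$ over all holomorphic $b:X_\epsilon\to\Delta$ with $b(z_i^\epsilon)=0$. We claim that
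\begin{equation}\label{eq:car}
\limsup_{\epsilon\to0}c_{ij}(\epsilon)\le k_{ij}/r.
\end{equation}
Take a sequence of such functions $b$ with $\epsilon\to0$. A subsequence converges on the disk of radius $r$ in $L_{ij}$, punctured at $z_i$ and $z_j$. The limit $b_*$ is bounded by $1$, so it extends across the punctures. On each annulus, the Cauchy estimates for the Laurent series of $b$, with constant term $b_0$, give
$$|b-b_0|\le2(|x|+|y|)/\rho\qquad\text{for }|x|,|y|\le\rho/2.$$
Hence $b(z_i^\epsilon)\to b_*(z_i)$ and $b(z_j^\epsilon)\to b_*(z_j)$. So $b_*(z_i)=0$, and the Schwarz lemma gives \eqref{eq:car}.

\smallskip
\emph{Step 4: the contradiction.} Suppose that each of these motions is contained in an ordinary motion of $\CC$ over $X_\epsilon$. Let $g_{ij}$ be the resulting map from the fiber over $z_i^\epsilon$ to the fiber over $z_j^\epsilon$. It fixes $0,1,\infty$ and lies in the isotopy class determined by $\Phi(z_i^\epsilon)$ and $\Phi(z_j^\epsilon)$. Since the leaves are single-valued,
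$$g_{23}\circ g_{12}=g_{13}.$$
Composing the holomorphic map in (T3) with linear functionals of norm one, we see that the Beltrami coefficient of $g_{ij}$ has norm at most $c_{ij}(\epsilon)$.

Now let $r\to1$. Using \eqref{eq:car}, choose $\epsilon=\epsilon(r)$ so small that $\limsup c_{ij}\le k_{ij}$ and $\Phi(z_i^\epsilon)\to t_i$. Along a subsequence, $g_{ij}$ converges uniformly to a quasiconformal map. The limit lies in the isotopy class of $h_{ij}$, and its Beltrami coefficient has norm at most $k_{ij}$. By (T2) it equals $h_{ij}$. Therefore $h_{23}\circ h_{12}=h_{13}$, which contradicts \eqref{eq:tri}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJMS} M. Beck, Y. Jiang, S. Mitra and H. Shiga, \emph{Extending holomorphic motions and monodromy}, Ann. Acad. Sci. Fenn. Math. \textbf{37} (2012), 53--67.

\bibitem{BF} E. Bedford and T. Firsova, \emph{Geometric proof of the $\lambda$-lemma}, arXiv:1501.04673.

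\bibitem{Be} L. Bers, \emph{Fiber spaces over Teichm\"uller spaces}, Acta Math. \textbf{130} (1973), 89--126.

\bibitem{BR} L. Bers and H. Royden, \emph{Holomorphic families of injections}, Acta Math. \textbf{157} (1986), 259--286.

\bibitem{Ch} E. M. Chirka, \emph{On the propagation of holomorphic motions}, Dokl. Akad. Nauk \textbf{397} (2004), 37--40.

\bibitem{Ea} C. J. Earle, \emph{On holomorphic cross-sections in Teichm\"uller spaces}, Duke Math. J. \textbf{36} (1969), 409--415.

\bibitem{EKK} C. J. Earle, I. Kra and S. L. Krushkal, \emph{Holomorphic motions and Teichm\"uller spaces}, Trans. Amer. Math. Soc. \textbf{343} (1994), 927--948.

\bibitem{FL} T. Firsova and M. Lyubich, \emph{$\lambda$-Lemma for families of Riemann surfaces and the critical loci of complex H\'enon maps}, arXiv:1404.3910.

\bibitem{GJ} F. P. Gardiner and Y. Jiang, \emph{Guiding isotopies and holomorphic motions}, arXiv:1304.7502.

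\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{Hu} J. H. Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology and dynamics}, vol. 1, Matrix Editions, 2006.

\bibitem{J} Y. Jiang, \emph{Winding numbers and full extendibility in holomorphic motions}, Conform. Geom. Dyn. \textbf{24} (2020), 109--117.

\bibitem{JM} Y. Jiang and S. Mitra, \emph{Monodromy, liftings of holomorphic maps, and extensions of holomorphic motions}, Conform. Geom. Dyn. \textbf{22} (2018), 333--344; arXiv:1804.03773.

\bibitem{L} M. Lyubich, \emph{Some typical properties of the dynamics of rational maps}, Russian Math. Surveys \textbf{38} (1983), 154--155.

\bibitem{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 193--217.

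\bibitem{Ro} J.-P. Rosay, \emph{Uniqueness in rough almost complex structures and differential inequalities}, arXiv:0911.0668.

\bibitem{Sh} H. Shiga, \emph{Extension of holomorphic motions and monodromy}, arXiv:1709.07819.

\bibitem{Sl} Z. S\l{}odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. \textbf{111} (1991), 347--355.

\bibitem{ST} D. Sullivan and W. Thurston, \emph{Extending holomorphic motions}, Acta Math. \textbf{157} (1986), 243--257.

\end{thebibliography}
\end{document}
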